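\documentclass{amsproc}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\numberwithin{Theorem}{section}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\DeclareMathOperator{\Int}{int}

\begin{document}
\title[Anderson's theorem and universal continua]{The failure of Anderson's theorem in higher dimensions and homogeneous universal continua}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary 54F15; Secondary 54F35, 54F45, 57N35}
\keywords{homogeneous, continuum, Menger compactum, universal space}

\begin{abstract}
For $n+2\leq m\leq 2n$ we construct a homogeneous, $n$-dimensional, $(n-1)$-connected and locally $(n-1)$-connected continuum in $\R^m$ which contains a copy of every $n$-dimensional compact subset of $\R^m$. These continua are neither manifolds nor Menger manifolds, so Anderson's classification of homogeneous curves fails in every higher dimension, and a question of Kallipoliti and Papasoglu has a negative answer. We then show that the bound $m\geq n+2$ is sharp.
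\end{abstract}

\maketitle

\section{Introduction}

By a \emph{continuum} we mean a compact connected metrizable space, and we call it \emph{homogeneous} when its homeomorphism group acts transitively. We show that if $n+2\leq m\leq 2n$, then every closed connected smooth $m$-manifold $M$ contains a homogeneous $n$-dimensional continuum which is locally $(n-1)$-connected, has the homotopy groups of $M$ below dimension $n$, and is universal for the $n$-dimensional compact subsets of $\R^m$. Its topology determines $m$.

Two theorems govern the familiar homogeneous curves. Hagopian \cite{H} characterized the solenoids, and Anderson \cite{A} proved that the circle and the Menger curve are the only locally connected examples. Further curves arise as bundles over these two with totally disconnected fibers \cite{Ca}. Clark \cite{C} extended the first theorem to bundles over tori, and Clark and Hurder \cite{CH} extended it to smooth matchbox manifolds of any dimension. The corresponding extension of the second theorem would say that a homogeneous $n$-dimensional $LC^{n-1}$ continuum is locally Euclidean or locally homeomorphic to the universal Menger compactum $\mu^n$, whose homogeneity is due to Bestvina \cite{Be}. For $n=2$, Bing and Borsuk \cite{BB} settled the locally contractible case. Kallipoliti and Papasoglu \cite{KP} asked whether $S^2$ and $\mu^2$ are the only locally connected, simply connected, homogeneous continua of dimension two. Our result gives a third one in $\R^4$, and infinitely many in all. It does the same in every dimension $n\geq 2$.

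The Sierpi\'nski carpet shows what has to be overcome: a point on the rim of a hole cannot be carried to a point which lies on no rim. Our spaces are also obtained by removing a dense family of thin sets from a manifold. But in codimension at least two a hole can be prolonged along an arc until its rim comes near any prescribed point. And for $m\leq 2n$ any two systems of holes can be made disjoint. We use these two facts in a generic inverse limit of manifolds with boundary. The scheme is that of the projective Fra\"{\i}ss\'e limits of Irwin and Solecki \cite{IS} (see also \cite{PS}, \cite{BK}), with the approximately commuting diagrams of Mioduszewski \cite{Mi}. The closest earlier examples built from manifolds are Jakobsche's \cite{J}. In the range $m\leq 2n$, Menger's own compacta $M^m_n\subset[0,1]^m$ are reported by Lewis to be non-homogeneous (see \cite{Le}). Our spaces are defined differently; we do not determine how the two are related, and we make no use of that result.

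We then show that in codimension one every homogeneous $n$-dimensional $LC^{n-1}$ continuum is an ANR, which extends a theorem of Mazurkiewicz \cite{Mz} on plane continua. This answers, for $LC^1$ continua only, Prajs's question \cite{P2} whether $S^2$ is the only two-dimensional simply connected homogeneous continuum in $\R^3$.

Throughout, $d$ denotes a metric on the space at hand, as well as the $\sup$ distance between maps, and $I=[0,1]$. A space is $LC^{k}$ if it is locally $j$-connected for all $j\leq k$. It has the \emph{disjoint $(a,b)$-cells property} if any two maps of $I^a$ and $I^b$ into it can be approximated by maps with disjoint images. Every $\mu^n$-manifold has the disjoint $(n,n)$-cells property \cite{Be}.

\section{Homogeneity}

\begin{Theorem}\label{Main}
Let $n+2\leq m\leq 2n$ and let $M$ be a closed connected smooth $m$-manifold. Then there is a continuum $X=X(M,n)$ which embeds in $M$ and has the following properties.
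\begin{enumerate}
\item $X$ is homogeneous.
\item $X$ is $n$-dimensional and $LC^{n-1}$ but is not an ANR, and $\pi_j(X)\cong\pi_j(M)$ for $j<n$.
\item $X$ contains a copy of every compact subset of $\R^m$ of dimension at most $n$, and of every finite $n$-complex which has an embedding in $M$ that is smooth on each simplex.
\item For $a,b\leq n$, $X$ has the disjoint $(a,b)$-cells property if and only if $a+b<m$.
\end{enumerate}
\end{Theorem}

In this section we construct $X$ and prove (1); the rest is proved in the next section. Put $t=m-n-1$. The hypothesis gives
\[
t\geq 1,\qquad 2t<m-1,\qquad n+t<m .
\]
Until the end of Section 3, a \emph{manifold} is a compact connected smooth $m$-manifold, possibly with boundary. A \emph{cell} in a manifold is an open set diffeomorphic to $\R^m$ or to the half-space $\R^{m-1}\times[0,\infty)$. A subset has \emph{size at most $a$} if it is covered by countably many smooth images of $I^a$, and it is \emph{thin} if it is compact and of size at most $t$.

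\begin{Lemma}\label{GP}
Let $A$ and $B$ be compact subsets of a manifold $N$, of sizes at most $a$ and $b$. Suppose that $a+b<m-1$, or that $a+b<m$ and $A\subset\Int N$. Then there are diffeomorphisms $g$ of $N$, arbitrarily close to the identity, with $g(A)\cap B=\emptyset$.
\end{Lemma}

\noindent\textbf{Proof}: Choose vector fields $\xi_1,\dots,\xi_s$ on $N$, tangent to $\partial N$, which span the tangent space of $N$ at each interior point and that of $\partial N$ at each boundary point. For $v\in\R^s$ let $g_v$ be the time one map of $\sum v_i\xi_i$. Put $c=m-1$ in the first case and $c=m$ in the second. By compactness, the derivative of $v\mapsto g_v(z)$ has rank at least $c$ for all $z\in A$ and all $v$ in some ball about $0$. Given smooth maps $\sigma:I^a\to N$ and $\sigma':I^b\to N$, consider the triples $(\alpha,\beta,v)$ with $v$ in this ball, $\sigma(\alpha)\in A$ and $g_v\sigma(\alpha)=\sigma'(\beta)$. Locally they lie in the common zero set of $c$ independent smooth functions. Since $a+b+s-c<s$, the $v$ which occur form a set of measure zero. Only countably many pairs $\sigma,\sigma'$ are needed, and so almost every small $v$ will do.\hfill$\square$

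\begin{Definition}
A continuous map $q:Y\to N$ of manifolds is a \emph{blow-up} if there is a thin set $S\subset N$, called a \emph{center} of $q$, such that $q^{-1}(S)\subset\partial Y$ and $q$ maps $Y-q^{-1}(S)$ diffeomorphically onto $N-S$.
\end{Definition}

A blow-up is onto, since $N-S$ is dense. It maps $\Int Y$ diffeomorphically onto $\Int N-S$, and so $q^{-1}(\partial N)\subset\partial Y$. Every diffeomorphism is a blow-up.

\begin{Lemma}\label{Basic}
\begin{enumerate}
\item A composition of blow-ups is a blow-up.
\item If $q:Y\to N$ is a blow-up and $V\subset N$ is a cell, then $q^{-1}(V)$ is $(n-1)$-connected.
\item Given blow-ups $q_1:Y_1\to N$ and $q_2:Y_2\to N$ and $\varepsilon>0$, there are a manifold $W$ and blow-ups $w_i:W\to Y_i$ with $d(q_1w_1,q_2w_2)<\varepsilon$.
\end{enumerate}
\end{Lemma}

\noindent\textbf{Proof}: $(1)$ Let $q:Y\to N$ and $q':Y'\to Y$ have centers $S$ and $S'$. The set $S\cup q(S')$ is compact. It is thin because $q$ is smooth off $q^{-1}(S)$ and an open subset of a cube is a countable union of cubes. Its preimage under $q$ is $q^{-1}(S)\cup S'\subset\partial Y\cup S'$, whose preimage under $q'$ lies in $\partial Y'$. Over its complement $qq'$ is a diffeomorphism.

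$(2)$ The set $q^{-1}(V)$ has the homotopy type of its manifold interior, which is diffeomorphic to $(V\cap\Int N)-S$. Here $V\cap \Int N\cong\R^m$. Since $n+t<m$, a smooth map of a disk of dimension at most $n$ into $\R^m$ is moved off $S$ by almost every translation. As $S$ is closed, this gives the claim.

$(3)$ Let $S_i$ be a center of $q_i$. Since $2t<m-1$, Lemma \ref{GP} gives a diffeomorphism $g$ within $\varepsilon$ of the identity with $g(S_1)\cap S_2=\emptyset$. Replacing $q_1$ by $gq_1$, it suffices to obtain $q_1w_1=q_2w_2$ when $S_1\cap S_2=\emptyset$. Let
\[
W=\{(y_1,y_2)\in Y_1\times Y_2\mid q_1(y_1)=q_2(y_2)\},
\]
with projections $w_1$ and $w_2$. Then $w_1$ identifies the part of $W$ over $N-S_2$ with an open subset of $Y_1$, and $w_2$ identifies the part over $N-S_1$ with an open subset of $Y_2$. These two parts cover $W$, and their smooth structures agree on the overlap. So $W$ is a compact smooth $m$-manifold. It is connected because its interior is $\Int N-(S_1\cup S_2)$. The set $q_1^{-1}(S_2)$ is thin, since $q_1$ is a diffeomorphism over a neighborhood of $S_2$. Its preimage in $W$ corresponds under $w_2$ to $q_2^{-1}(S_2)\subset\partial Y_2$, and $w_1$ is a diffeomorphism over its complement. Thus $w_1$ is a blow-up, and by symmetry so is $w_2$.\hfill$\square$

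\medskip

The next lemma is the only place where $t\geq 1$ is used. Notice that $y_0$ is allowed to be a boundary point.

\begin{Lemma}\label{Finger}
Let $O$ be a connected open subset of a manifold $Y$, let $y_0\in O$, and let $B\subset O$ be open and nonempty. Then there is a blow-up $\varphi:Y\to Y$ which is the identity off $O$, maps $O$ into $O$, and has $\varphi(y_0)\in B$.
\end{Lemma}

\noindent\textbf{Proof}: The diffeomorphisms supported in $O$ act transitively on $O\cap\Int Y$. So it suffices to move a boundary point $y_0$ into the interior. Working in a cell, we need a map $\varphi$ of $H=\R^{m-1}\times[0,\infty)$ onto itself which is the identity outside a compact set, is a blow-up with center the arc $S=\{0\}\times I$, and sends the origin to $(0,1)$.

Write points of $H$ as $(z,s)$. Choose smooth functions $\beta(z)$ and $\gamma(z)$, depending only on $|z|$, as follows. The function $\beta$ decreases strictly from $1$ to $0$ as $|z|$ goes from $0$ to $1$, and vanishes for $|z|\geq1$. The function $\gamma$ vanishes for $|z|\leq 1$, and increases strictly to infinity for $|z|\geq 1$. Let $\kappa$ be smooth and compactly supported, with $\kappa(0)=1$ and $\kappa'>-1$. Then
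\[
\theta(z,s)=(z,\,s+\kappa(s)\beta(z))
\]
is a diffeomorphism of $H$ onto $H'=\{s\geq\beta(z)\}$. On $H'$ the function $u=s-\beta(z)+\gamma(z)$ is nonnegative, proper, and nondecreasing in $|z|$. It vanishes exactly on $\theta(D)$, where $D=\{|z|\leq 1,\ s=0\}\subset\partial H$. Let $\chi:[0,\infty)\to I$ be smooth and nondecreasing, zero only at $0$, and equal to $1$ on $[1,\infty)$. Put
\[
\psi(z,s)=(\chi(u(z,s))\,z,\;s),\qquad \varphi=\psi\theta .
\]
Then $\psi$ maps $\theta(D)$ onto $S$. Where $u>0$, the function $|z|\mapsto\chi(u)|z|$ has positive derivative and the Jacobian of $\psi$ is nonsingular. The slice of $\{u>0\}$ at height $s$ is mapped bijectively onto $\R^{m-1}-\{0\}$ if $s\leq 1$, and onto $\R^{m-1}$ if $s>1$. Hence $\varphi$ maps $H-D$ diffeomorphically onto $H-S$. It is the identity outside a compact set, and $\varphi(0,0)=(0,1)$.\hfill$\square$

\begin{Lemma}\label{Tower}
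There is an inverse sequence $M=M_0\leftarrow M_1\leftarrow\cdots$ of manifolds and blow-ups, with bonding maps $p^l_k:M_l\to M_k$, satisfying the following condition.
\begin{itemize}
\item[$(\ast)$] For every $k$, every blow-up $q:Y\to M_k$ and every $\varepsilon>0$, there are arbitrarily large $l$ and blow-ups $r:M_l\to Y$ with $d(qr,p^l_k)<\varepsilon$.
\end{itemize}
\end{Lemma}

\noindent\textbf{Proof}: There are countably many manifolds $Y$ up to diffeomorphism, and the blow-ups $Y\to M_k$ form a separable metric space. So once $M_k$ has been chosen, it suffices to treat countably many pairs $(q,\varepsilon)$ for it. Arrange these requirements, for all $k$, so that each is treated at some stage $i\geq k$. At that stage apply Lemma \ref{Basic}(3) to $p^i_k$ and $q$, and put $M_{i+1}=W$, $p_i^{i+1}=w_1$ and $r=w_2$. Composing $r$ with bonding maps makes $l$ as large as we please.\hfill$\square$

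\medskip

We fix such a sequence and let $X$ be its inverse limit, with projections $p_k:X\to M_k$. Then $X$ is a continuum. We now strengthen $(\ast)$ so that it keeps track of an arbitrary point of $X$.

\begin{Lemma}\label{Pointed}
For every $k$ and $\varepsilon>0$ there is a $\delta\in(0,\varepsilon)$ with the following property. Let $q:Y\to M_k$ be a blow-up, and let $x\in X$ and $y\in Y$ satisfy $d(q(y),p_k(x))<\delta$. Then for every $\tau>0$ there are arbitrarily large $l$ and blow-ups $r:M_l\to Y$ with
\[
d(qr,p^l_k)<\varepsilon\quad\text{and}\quad d(rp_l(x),y)<\tau .
\]
\end{Lemma}

\noindent\textbf{Proof}: Choose $\delta<\varepsilon/2$ so that every $\delta$-ball in $M_k$ lies in a cell of diameter less than $\varepsilon/2$. Let $V$ be such a cell containing the $\delta$-ball about $p_k(x)$. By $(\ast)$ there is a blow-up $r':M_l\to Y$ with $d(qr',p^l_k)<\delta$. Both $y$ and $y_0=r'p_l(x)$ lie in $O=q^{-1}(V)$, which is connected by Lemma \ref{Basic}(2). Lemma \ref{Finger} gives a blow-up $\varphi$ with $d(\varphi(y_0),y)<\tau$ and $d(q\varphi,q)<\varepsilon/2$. Take $r=\varphi r'$.\hfill$\square$

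\medskip

\noindent\textbf{Proof of Theorem \ref{Main}(1)}: Given $x,y\in X$, put $x_i=x$ for $i$ even and $x_i=y$ for $i$ odd. We construct integers $0=k_0<k_1<\cdots$ and blow-ups $r_i:M_{k_{i+1}}\to M_{k_i}$.

Suppose that $k_i$ and $r_0,\dots,r_{i-1}$ are known. Let $\mathcal{F}_i$ be the finite set of all maps with domain $M_{k_i}$ which are compositions of bonding maps and of $r_0,\dots,r_{i-1}$, the identity included. Choose $\varepsilon_i>0$ so that each $f\in\mathcal{F}_i$ takes points less than $\varepsilon_i$ apart to points less than $2^{-i}$ apart. Let $\delta_i$ be given by Lemma \ref{Pointed} for $k_i$ and $\varepsilon_i$. We require
\[
(a_i)\quad d\bigl(r_ip_{k_{i+1}}(x_i),\,p_{k_i}(x_{i+1})\bigr)<\delta_i,
\qquad
(b_i)\quad d\bigl(r_ir_{i+1},\,p^{k_{i+2}}_{k_i}\bigr)<\varepsilon_i .
\]
To begin, take $k_1=1$ and $r_0=\varphi p^1_0$, where $\varphi$ is given by Lemma \ref{Finger} for $O=M_0$ and is chosen to make $(a_0)$ hold. Once $r_i$ satisfies $(a_i)$, the number $\delta_{i+1}$ is defined. We apply Lemma \ref{Pointed} to $q=r_i$, the points $x_{i+1}\in X$ and $p_{k_{i+1}}(x_i)\in M_{k_{i+1}}$, and $\tau=\delta_{i+1}$. This gives $k_{i+2}$ and $r_{i+1}$ satisfying $(b_i)$ and $(a_{i+1})$.

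Put $u_i=r_ip_{k_{i+1}}:X\to M_{k_i}$, and let $f\in\mathcal{F}_i$. By $(b_i)$, the map $fp^{k_{i+2}}_{k_i}u_{i+2}$ is within $2^{-i}$ of $fr_ir_{i+1}r_{i+2}p_{k_{i+3}}$. Since $fr_i\in\mathcal{F}_{i+1}$, $(b_{i+1})$ shows that the latter is within $2^{-i-1}$ of $fu_i$. So for $e\in\{0,1\}$ and each $j$, the maps $p^{k_i}_ju_i$ converge uniformly as $i\to\infty$ through $i\equiv e\pmod 2$. The limits are the coordinates of a map $h_e:X\to X$, and summing the errors gives
\[
d(fp_{k_i}h_e,\,fu_i)\leq 2^{1-i}\qquad\text{for } i\equiv e \pmod 2,\ f\in\mathcal{F}_i .
\]

Now fix $j$, and take $f=p^{k_i}_j$ with $i\equiv e$ large. In the list
\[
p_jh_eh_{1-e},\qquad fr_ip_{k_{i+1}}h_{1-e},\qquad fr_ir_{i+1}p_{k_{i+2}},\qquad p_j
\]
each map is within $2^{1-i}$ of the next, by the last estimate for $i$, the same estimate for $i+1$, and $(b_i)$. Letting $i\to\infty$, we find that $h_0$ and $h_1$ are mutually inverse. And for $i$ even, $(a_i)$ shows that $fu_i(x)$ is within $2^{-i}$ of $p_j(y)$. Hence $h_0(x)=y$.\hfill$\square$

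\section{Universality}

We first compare $X$ with the manifolds $M_k$. We use repeatedly that, given $\varepsilon>0$, for all large $k$ there is an $\eta>0$ such that points of $X$ whose images under $p_k$ are within $\eta$ of each other are within $\varepsilon$ of each other.

\begin{Lemma}\label{Embed}
The map $p_0:X\to M$ is a uniform limit of embeddings.
\end{Lemma}

\noindent\textbf{Proof}: A blow-up $q:Y\to N$ is a uniform limit of embeddings: push $Y$ slightly into its interior along a collar and then apply $q$. So if $e_k:M_k\to M$ is an embedding, there are embeddings $e_{k+1}:M_{k+1}\to M$ with $e_{k+1}p_{k+1}$ arbitrarily close to $e_kp_k$. Choose $\eta_k\to0$ so that the fibers of $p_k$ have diameter less than $\eta_k$. The maps $X\to M$ whose fibers have diameter less than $\eta_k$ form an open set containing $e_kp_k$. Start with $e_0=id$ and make the successive changes small enough. Then $e_kp_k$ converges to a map which lies in all of these open sets and is as close to $p_0$ as we wish.\hfill$\square$

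\begin{Lemma}\label{Lift}
Let $K$ be a finite complex of dimension at most $n$ and let $L$ be a subcomplex. Given $f:L\to X$, an extension $F:K\to M_k$ of $p_kf$, and $\varepsilon>0$, there is an extension $F':K\to X$ of $f$ with $d(p_kF',F)<\varepsilon$.
\end{Lemma}

\noindent\textbf{Proof}: The same statement holds with a blow-up in place of $p_k$. Indeed, by Lemma \ref{Basic}(2) preimages of small cells are $(n-1)$-connected, so one can lift one skeleton at a time in a fine subdivision of $K$; this is the standard lifting lemma for $UV^{n-1}$ maps \cite{La}. Starting with $F_k=F$, we thus obtain extensions $F_l:K\to M_l$ of $p_lf$ for $l>k$ with
\[
d(p^{l+1}_jF_{l+1},\,p^l_jF_l)<\varepsilon\, 2^{-l-2}\quad\text{for all } j\leq l .
\]
The limits of $p^l_jF_l$ as $l\to\infty$ are the coordinates of $F'$.\hfill$\square$

\begin{Definition}
A compact set $P\subset\Int M_k$ is \emph{evasive} if for every thin $S\subset M_k$ there are diffeomorphisms $g$ of $M_k$, arbitrarily close to the identity, with $g(P)\cap S=\emptyset$.
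\end{Definition}

Diffeomorphisms preserve this property. By Lemma \ref{GP}, every compact subset of $\Int M_k$ of size at most $n$ is evasive.

\begin{Lemma}\label{Evasive}
If $P\subset\Int M_k$ is evasive, there are embeddings $e:P\to X$ with $p_ke$ arbitrarily close to the inclusion.
\end{Lemma}

\noindent\textbf{Proof}: Let $\mathcal{E}$ be the closure, in the space of maps $P\to M_k$, of the set of restrictions of diffeomorphisms of $M_k$. For $l>k$ let $S_l$ be a center of $p^l_k$. The members of $\mathcal{E}$ which miss $S_l$ form a dense open subset of $\mathcal{E}$, and so do those whose fibers have diameter less than $1/l$. By Baire's theorem there is an embedding $e':P\to M_k$, as close to the inclusion as we wish, which misses every $S_l$. Then $p_k$ maps the compact set $p_k^{-1}(e'(P))$ bijectively onto $e'(P)$, and we take $e=p_k^{-1}e'$.\hfill$\square$

\medskip

\noindent\textbf{Proof of Theorem \ref{Main}(2)--(4)}: By Lemma \ref{Embed}, $X$ embeds in $M$.

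$(2)$ The sets $p_k^{-1}(V)$, with $V$ a cell in $M_k$, form a basis for $X$. They are $(n-1)$-connected by Lemma \ref{Lift}, and so $X$ is $LC^{n-1}$. The same lemma shows that $p_0$ induces isomorphisms on $\pi_j$ for $j<n$.

To see that $\dim X\leq n$, we show that every map $f:A\to S^n$ defined on a closed set $A\subset X$ extends to $X$. For some $k$ there is a smooth map $F:M_k\to\R^{n+1}$ with $|Fp_k-f|<1/4$ on $A$. By Sard's theorem we may suppose that $0$ is a regular value of $F$ and of $F|\partial M_k$. Then $S=F^{-1}(0)$ is a compact $t$-dimensional submanifold transverse to $\partial M_k$. Let
\[
Y=\{(z,v)\in M_k\times S^n\mid F(z)=|F(z)|\,v\},
\]
with projections $q:Y\to M_k$ and $\nu:Y\to S^n$. Polar coordinates normal to $S$ make $Y$ a smooth manifold with corners, with $q^{-1}(S)=S\times S^n$ in its boundary. The corners lie over $S\cap\partial M_k$. After they are smoothed, $q$ is a blow-up with center $S$. By $(\ast)$ there is a blow-up $r:M_l\to Y$ with $|Fqr-Fp^l_k|<1/4$. On $A$ the map $\nu rp_l:X\to S^n$ is the normalization of $Fqrp_l$, which is within $1/2$ of $f$. So its restriction to $A$ is homotopic to $f$, and $f$ extends by the homotopy extension theorem.

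Applying Lemma \ref{Evasive} to a small smooth $n$-sphere in $\Int M_k$, with $k$ large, we find that $X$ contains $n$-spheres of arbitrarily small diameter. So $\dim X=n$. By the previous paragraph each of these spheres is a retract of $X$, and so is not contractible in $X$. Hence $X$ is not an ANR.

$(3)$ The statement about complexes follows from Lemma \ref{Evasive}. By a theorem of \v{S}tan'ko \cite{S}, every compact subset of $\R^m$ of dimension at most $n$ embeds in Menger's compactum $M^m_n\subset I^m$. So it is enough to show that $M^m_n$, placed in a cell of $M$, is evasive.

Let $\Gamma_j$ be the $n$-skeleton of the subdivision of $I^m$ into cubes of side $3^{-j}$. By the definition of $M^m_n$, each of its points has at most $n$ coordinates lying in the open middle third of an interval of this subdivision. Consider the flow of the vector field
\[
-\sum_{i=1}^m\sin(2\pi3^jz_i)\,\partial/\partial z_i ,
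\]
multiplied by a nonnegative compactly supported function equal to $1$ on $I^m$. It moves no point further than $\sqrt m\,3^{-j}$. On $I^m$ it carries each coordinate lying in an outer third uniformly towards the nearest multiple of $3^{-j}$. So it eventually carries $M^m_n$ into any given neighborhood of $\Gamma_j$. Given a thin set $S$, take $j$ large and use Lemma \ref{GP} to find $g$ near the identity with $g(\Gamma_j)\cap S=\emptyset$. The flow at a large time, followed by $g$, moves $M^m_n$ off $S$.

$(4)$ Suppose that $a+b<m$, and let two maps of $I^a$ and $I^b$ into $X$ be given. For $k$ large, approximate their projections to $M_k$ by maps with disjoint images, using general position. Close lifts of these, given by Lemma \ref{Lift}, are the required approximations.

For the converse it suffices to treat $a+b=m$. Take smooth disks $D$ and $D'$ of dimensions $a$ and $b$ in a cell of $M$ which meet transversely in one interior point. By a degree argument there is an $\eta>0$ such that any maps $D\to M$ and $D'\to M$ within $\eta$ of the inclusions have intersecting images. By Lemmas \ref{Evasive} and \ref{Embed} there are embeddings $e:D\cup D'\to X$ and $e':X\to M$ with $e'e$ within $\eta/2$ of the inclusion. Since $e'$ is injective, all sufficiently close approximations of $e|D$ and $e|D'$ have intersecting images.\hfill$\square$

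\medskip

It follows from (2) that $X$ is not a topological manifold, and from (4) that it is not a $\mu^n$-manifold and that it determines $m$. In particular $X(S^4,2)$ is a locally connected, simply connected, homogeneous continuum of dimension two in $\R^4$ which is neither $S^2$ nor $\mu^2$. This answers the question of \cite{KP}. In fact no finite list will do.

\begin{Corollary}
For each $n\geq 2$ there are infinitely many topologically distinct homogeneous continua which are $n$-dimensional, $(n-1)$-connected and $LC^{n-1}$.
\end{Corollary}

\noindent\textbf{Proof}: Let $N_g$ be the connected sum of $g$ copies of $S^n\times S^n$, which is $(n-1)$-connected. A generic map of a finite $n$-complex into $S^{2n}$ has finitely many transverse double points and no other singularities. Replace a small ball about each double point by a punctured copy of $S^n\times S^n$, in which the two linked $(n-1)$-spheres bound disjoint disks. This embeds the complex in some $N_g$, and so in $X(N_g,n)$. In particular the $n$-skeleton of every simplex embeds in some $X(N_g,n)$. But by \cite{G}, if the $n$-skeleton of a $j$-simplex embeds in a $2n$-manifold, then $j$ is bounded in terms of $n$ and the $n$th mod $2$ Betti number of the manifold. Since $X(N_g,n)$ embeds in $N_g$, these continua represent infinitely many homeomorphism types.\hfill$\square$

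\section{Codimension one}

We now show that nothing of this kind happens when $m=n+1$. We use the Effros theorem \cite{E}: for a homogeneous continuum and $\varepsilon>0$, any two sufficiently close points are related by a homeomorphism within $\varepsilon$ of the identity.

\begin{Theorem}\label{Codim}
Let $n\geq 2$. Every homogeneous $n$-dimensional $LC^{n-1}$ continuum $X\subset S^{n+1}$ is an ANR. If $n=2$, then $X$ is a closed surface.
\end{Theorem}

\noindent\textbf{Proof}: We first show that every component $G$ of $S^{n+1}-X$ has $\partial G=X$. Suppose instead that $x\in X-\partial G$. Let $B$ be an open round ball about $x$ whose closure misses $\overline G$. Since $X$ is nowhere dense, we may choose $z\in G$ and $z'\in B-X$. Let $W$ be the component of $X-\partial G$ containing $x$. It is open in $X$ because $X$ is locally connected.

Recall Borsuk's criterion: a compact set separates $z$ from $z'$ exactly when its inclusion into $S^{n+1}-\{z,z'\}$ is essential. It holds for $\partial G$. So for every homeomorphism $g$ of $X$ sufficiently close to the identity, $g(\partial G)$ separates $z$ from $z'$ and misses $B$, and $g(x)\in W\cap B$. The connected sets $G$ and $g(W)\cup B$ both miss $g(\partial G)$, and they contain $z$ and $z'$ respectively. They therefore lie in different components of $S^{n+1}-g(\partial G)$, and so $g(W)$ misses $\overline G$. Since $g(W)$ is connected and meets $W$, we get $g(W)\subset W$. The same holds for $g^{-1}$, and so $g(W)=W$. By the Effros theorem $X-W$ is then open. As it contains $\partial G\neq\emptyset$, this contradicts the connectedness of $X$.

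It follows that no proper closed subset $A$ of $X$ separates $S^{n+1}$. By Alexander duality $\check H^n(A;\Z)=0$, and since $\dim A\leq n$,
\[
\check H_n(A;\Z)=\mathrm{Hom}(\check H^n(A;\Z),\Z)=0 .
\]
So $X$ is locally connected in dimension $n$ in the sense of integral \v{C}ech homology. By a theorem of Hurewicz \cite{Hu}, for $n\geq2$ an $LC^{n-1}$ compactum with this property is $LC^n$. And an $n$-dimensional $LC^n$ compactum is an ANR. Finally, a homogeneous two-dimensional ANR is a surface \cite{BB}.\hfill$\square$

\medskip

In particular, $S^2$ is the only two-dimensional simply connected $LC^1$ homogeneous continuum in $\R^3$. We can now say exactly when each phenomenon occurs.

\begin{Theorem}
For $2\leq n<m$ the following are equivalent.
\begin{enumerate}
\item $m\geq n+2$.
\item $\R^m$ contains a homogeneous $n$-dimensional $LC^{n-1}$ continuum which is not an ANR.
\item $\R^m$ contains a homogeneous $n$-dimensional continuum in which every $n$-dimensional compact subset of $\R^m$ embeds.
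\end{enumerate}
\end{Theorem}

\noindent\textbf{Proof}: If $n+2\leq m\leq 2n$, then $X(S^m,n)$ satisfies $(2)$ and $(3)$; it embeds in $\R^m$ because it is a proper subset of $S^m$. If $m\geq 2n+1$, then $\mu^n$ does \cite{Be}. If $m=n+1$, then $(2)$ fails by Theorem \ref{Codim}. And $(3)$ fails by Prajs's theorem \cite{P1} that a homogeneous continuum in $\R^{n+1}$ containing an $n$-cube is an $n$-manifold, since an $n$-manifold contains no $n$-cube with an arc attached at an interior point.\hfill$\square$

\begin{thebibliography}{Mz}

\bibitem[A]{A} R. D. Anderson, \emph{One-dimensional continuous curves and a homogeneity theorem}, Ann. of Math. (2) \textbf{68} (1958), 1--16.

\bibitem[BK]{BK} A. Barto\v{s} and W. Kubi\'s, \emph{Hereditarily indecomposable continua as generic mathematical structures}, arXiv:2208.06886.

\bibitem[Be]{Be} M. Bestvina, \emph{Characterizing $k$-dimensional universal Menger compacta}, Mem. Amer. Math. Soc. \textbf{71} (1988), no. 380.

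\bibitem[BB]{BB} R. H. Bing and K. Borsuk, \emph{Some remarks concerning topologically homogeneous spaces}, Ann. of Math. (2) \textbf{81} (1965), 100--111.

\bibitem[Ca]{Ca} J. H. Case, \emph{Another $1$-dimensional homogeneous continuum which contains an arc}, Pacific J. Math. \textbf{11} (1961), 455--469.

\bibitem[C]{C} A. Clark, \emph{A generalization of Hagopian's theorem and exponents}, Topology Appl. \textbf{117} (2002), 273--283.

\bibitem[CH]{CH} A. Clark and S. Hurder, \emph{Homogeneous matchbox manifolds}, Trans. Amer. Math. Soc. \textbf{365} (2013), 3151--3191.

\bibitem[E]{E} E. G. Effros, \emph{Transformation groups and $C^*$-algebras}, Ann. of Math. (2) \textbf{81} (1965), 38--55.

\bibitem[G]{G} X. Goaoc, I. Mabillard, P. Pat\'ak, Z. Pat\'akov\'a, M. Tancer and U. Wagner, \emph{On generalized Heawood inequalities for manifolds: a van Kampen--Flores-type nonembeddability result}, Israel J. Math. \textbf{222} (2017), 841--866.

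\bibitem[H]{H} C. L. Hagopian, \emph{A characterization of solenoids}, Pacific J. Math. \textbf{68} (1977), 425--435.

\bibitem[Hu]{Hu} W. Hurewicz, \emph{Homotopie, Homologie und lokaler Zusammenhang}, Fund. Math. \textbf{25} (1935), 467--485.

\bibitem[IS]{IS} T. Irwin and S. Solecki, \emph{Projective Fra\"{\i}ss\'e limits and the pseudo-arc}, Trans. Amer. Math. Soc. \textbf{358} (2006), 3077--3096.

\bibitem[J]{J} W. Jakobsche, \emph{Homogeneous cohomology manifolds which are inverse limits}, Fund. Math. \textbf{137} (1991), 81--95.

\bibitem[KP]{KP} M. Kallipoliti and P. Papasoglu, \emph{Simply connected homogeneous continua are not separated by arcs}, Topology Appl. \textbf{154} (2007), 3039--3047; arXiv:math/0611817.

\bibitem[La]{La} R. C. Lacher, \emph{Cell-like mappings. I}, Pacific J. Math. \textbf{30} (1969), 717--731.

\bibitem[Le]{Le} W. Lewis, \emph{The classification of homogeneous continua}, Soochow J. Math. \textbf{18} (1992), 85--121.

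\bibitem[Mz]{Mz} S. Mazurkiewicz, \emph{Sur les continus homog\`enes}, Fund. Math. \textbf{5} (1924), 137--146.

\bibitem[Mi]{Mi} J. Mioduszewski, \emph{Mappings of inverse limits}, Colloq. Math. \textbf{10} (1963), 39--44.

\bibitem[PS]{PS} A. Panagiotopoulos and S. Solecki, \emph{A combinatorial model for the Menger curve}, J. Topol. Anal. \textbf{14} (2022), 203--229.

\bibitem[P1]{P1} J. R. Prajs, \emph{Homogeneous continua in Euclidean $(n+1)$-space which contain an $n$-cube are $n$-manifolds}, Trans. Amer. Math. Soc. \textbf{318} (1990), 143--148.

\bibitem[P2]{P2} J. R. Prajs, \emph{Thirty open problems in the theory of homogeneous continua}, Open Problems in Topology II, Elsevier, 2007.

\bibitem[S]{S} M. A. \v{S}tan'ko, \emph{Solution of Menger's problem in the class of compacta}, Dokl. Akad. Nauk SSSR \textbf{201} (1971), 1299--1302.

\end{thebibliography}

\end{document}
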